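\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[A massless phase of $SU(N)$ lattice Yang--Mills theory]{A Massless Phase of $SU(N)$ Lattice Yang--Mills Theory in Four Dimensions}
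\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guth (1980) and Fr\"ohlich and Spencer (1982) established the Coulomb phases of abelian lattice gauge theories in four dimensions. We prove that a pure gauge theory with a simple gauge group can be massless as well. Consider $SU(N)$ lattice Yang--Mills theory on $\Z^d$, $d\geq4$, with the fundamental--adjoint plaquette action $\beta_F\Re\tr U_p+\beta_A|\tr U_p|^2$ of Bhanot and Creutz (1981). There is a constant $M=M(d)$ such that, for $M\leq\beta_F\leq N^2/M$ and $\beta_A\geq MN^2$, the transfer operator has no gap and a gauge invariant two point function decays no faster than $|x|^{-d}$. This region reaches zero bare coupling and survives in the 't~Hooft limit. In particular, for large $N$, Wilson's action in the sum of the fundamental and adjoint representations is massless on an interval of couplings. A variant of the action has both an area law and no mass gap. The proof rests on an integration by parts formula in the direction of scalar matrices, which is not tangent to $SU(N)$.
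\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec.1}

Let $K=SU(N)$, regarded as a subgroup of $U(N)$, and fix a dimension $d\geq4$. We write $\tr=N^{-1}\Tr$ for the normalized trace, $|g|$ for the operator norm of a matrix, and $|x|$ for the maximum norm of $x\in\Z^d$. Constants $C,c$ depend only on $d$. Constants $C_*,c_*$ may also depend on $N$, the couplings and the state.

\begin{notation}[Lattice gauge fields]
A \textbf{gauge field} on $\Z^d$ or on $(\Z/L\Z)^d$ assigns $U_e\in K$ to each oriented edge, with $U_{-e}=U_e^{-1}$. Its holonomy around a plaquette $p$ is $U_p$. An \textbf{observable} is a real function of $U$ which is invariant under gauge transformations. A \textbf{$j$-form} is a real function on oriented $j$-cells which is odd under change of orientation. We write $\dd$ for the coboundary, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $\ell^2$ inner product and norm over positively oriented cells. For a one form $a$, $e^{ia}U$ is the $U(N)$-valued field $e\mapsto e^{ia_e}U_e$.
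\end{notation}

\begin{definition}[Yang--Mills states]\label{def.state}
Given $\beta_F,\beta_A,\beta_2\geq0$, let
\begin{equation}\label{e.action}
S(g):=\beta_F\Re\tr g+\beta_A|\tr g|^2+\beta_2\Re\left[(\tr g)^2\right],\qquad g\in U(N),
\end{equation}
and $H(U):=\sum_pS(U_p)$. The Yang--Mills measure on $(\Z/L\Z)^d$ is
\[
d\mu_L(U)=Z_L^{-1}e^{H(U)}\prod_edU_e,
\]
where $dU_e$ is normalized Haar measure on $K$. A \textbf{periodic state} is any weak limit $\mu$ of the $\mu_L$ along a sequence of even $L\to\infty$.
\end{definition}

The main case is $\beta_2=0$, the fundamental--adjoint action of \cite{BC}. The third coupling is only needed for Corollary \ref{cor.area}. Periodic states exist by compactness and are invariant under the translations $\tau_x$ and all other lattice symmetries.

Let $\theta$ be reflection in $\{x_1=0\}$. Because $e^S$ is of positive type, the form $(f,f'):=\E[\theta f\cdot f']$ is non-negative on square integrable observables of the half space $\{x_1\geq0\}$. On the resulting Hilbert space, $\tau_{e_1}$ induces a self-adjoint \textbf{transfer operator} $T$ with $0\leq T\leq1$; see \cite{OS,Seiler}.

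\begin{definition}[Mass gap]\label{def.gap}
The state $\mu$ has a \textbf{mass gap} if the spectrum of $T$ lies in $[0,e^{-m}]\cup\{1\}$ for some $m>0$.
\end{definition}

If all local observables cluster exponentially at a common rate, then there is a mass gap. The eigenvalue $1$ is allowed to be degenerate, so a mere multiplicity of vacua does not count as masslessness.

Makeenko and Migdal \cite{MM} proposed to study Yang--Mills fields by integrating by parts in the functional integral. In two dimensions this is now a rigorous and effective method; see \cite{Levy,Driver,Dahlqvist}. Our starting point is Driver's paper \cite{Driver}, which justifies a variation that does not preserve the space carrying the measure, and which names $d=4$ as the case one would really like to treat. The central question there is the mass gap \cite{JW}. On the lattice it is commonly asked for every coupling. For example, \cite[Problem 5.1]{Ch1} asks for exponential decay at all $\beta$ for Wilson's action with any compact non-abelian matrix group. A gap is known at strong coupling \cite{OS}, also with 't~Hooft's scaling \cite{SZZ}, and at semi-strong coupling on anisotropic lattices \cite{Shen}.

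The classical results in the other direction are abelian. Guth \cite{Guth} and Fr\"ohlich and Spencer \cite{FS} established the Coulomb phase of the $U(1)$ theory in four dimensions. An intermediate massless phase for $\Z_N$ was predicted in \cite{EPS}, observed in \cite{CJR}, and proved for large $N$ in \cite{FS}. Formally, (\ref{e.action}) becomes a $\Z_N$ theory at $\beta_A=\infty$, so it is natural to guess that this phase continues to finite $\beta_A$. Nguyen, Sulejmanpasic and \"Unsal \cite{NSU} argue that a photon phase is a generic possibility for theories with $\Z_N$ center symmetry, arising when center vortices proliferate and monopoles do not. Numerical evidence for $\Z_N$ models is given in \cite{GLS}. The physical picture in this paper is due to these authors.

The proofs in \cite{Guth,FS} rely on abelian duality. At finite $\beta_A$ the center is coupled to a weakly coupled $SU(N)/\Z_N$ field whose long distance behavior is unknown. I know of no earlier proof of masslessness for these actions.

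The main aim of this paper is to give such a proof. With $\beta_2=0$, we show that no periodic state has a mass gap when
\begin{equation}\label{e.region}
M\leq\beta_F\leq N^2/M\quad\text{and}\quad\beta_A\geq MN^2,\qquad M=M(d).
\end{equation}
The classical continuum limit of the action is the Yang--Mills action with inverse squared coupling proportional to $\beta_F+2\beta_A$, so (\ref{e.region}) contains arbitrarily weak couplings. For large $N$ it also contains any fixed 't~Hooft couplings with $0<\beta_F/N^2\leq1/M$ and $\beta_A/N^2\geq M$. Hence a lattice mass gap does not follow from simplicity of the group, reflection positivity, lattice symmetry and weak coupling, even for single plaquette actions. By Corollary \ref{cor.area}, it does not follow even if the area law is added to this list.

The result has the following limits. It requires $N$ to be large, and I have not computed $M$. It says nothing about the line $\beta_A=0$ or about the continuum theory of \cite{JW}. The slowly decaying field that we construct is exponentially localized but is not a function of one plaquette. Thus we disprove the mass gap in its spectral sense, and leave open the decay of the particular plaquette correlation used to phrase \cite[Problem 5.1]{Ch1}.

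\subsection{Guide to the reader}
Section \ref{sec.2} states the results.
\begin{enumerate}
\item Theorem \ref{thm.main} is the main theorem. Corollaries \ref{cor.wilson} and \ref{cor.area} concern Wilson's action and the area law.
\item Theorem \ref{thm.ibp} is an integration by parts estimate for the variation $U\to e^{ia}U$.
\item Theorem \ref{thm.rough} shows that plaquettes with even one outlying eigenvalue are rare.
\item Theorem \ref{thm.flux} constructs a closed two form which responds to this variation.
\end{enumerate}
The main theorem is deduced at the end of Section \ref{sec.2}. Section \ref{sec.3} explains the mechanism informally. Theorems \ref{thm.ibp}, \ref{thm.rough} and \ref{thm.flux} are proved in Sections \ref{sec.4}, \ref{sec.5} and \ref{sec.6}. Appendix \ref{sec.A} contains two lemmas on closed forms, and Appendix \ref{sec.B} proves the area law.

\section{Stochastic formulation and statement of the theorems}\label{sec.2}

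\subsection{The stochastic framework}

\begin{assumption}\label{ass}
We have $\beta_A\geq MN^2$ and one of the following holds:
\begin{itemize}
\item[(I)] $\beta_2=0$ and $M\leq\beta_F\leq N^2/M$;
\item[(II)] $N$ is even, $M\leq\beta_2\leq N^2/M$ and $0\leq\beta_F\leq1/(8d)$.
\end{itemize}
\end{assumption}

Here $M\geq1$ will be chosen large, depending only on $d$. The assumption implies
\begin{equation}\label{e.b}
N\geq M\quad\text{and}\quad b:=\beta_F+\beta_2\leq2N^2/M.
\end{equation}
Let $Z_0=\{1\}$ in case (I) and $Z_0=\{\pm1\}$ in case (II), and set
\[
\delta(g):=\min_{z\in Z_0}|g-z|,\qquad g\in U(N).
\]

Write $\dot S(g)$ and $\ddot S(g)$ for the first two derivatives of $t\mapsto S(e^{it}g)$ at $t=0$. The adjoint term does not contribute, so
\begin{equation}\label{e.derivs}
|\dot S|\leq2b,\qquad|\ddot S|\leq4b.
\end{equation}
For a $U(N)$-valued field $U$, define the one form $J(U)$ by requiring
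\begin{equation}\label{e.J}
\langle J(U),a\rangle=\sum_p\dot S(U_p)(\dd a)_p
\end{equation}
for all finitely supported $a$. Thus $J_e$ is a signed sum over the $2(d-1)$ plaquettes containing $e$.

We now spread each $U_e$ slightly in the scalar direction. Let $\eps:=4\pi/N$, and let $\rho$ be the probability density proportional to $\cos^6(Nt/8)1_{|t|\leq\eps}$. Put $\Lambda(j):=\log\int e^{tj}\rho(t)\,dt$, so that $|\Lambda'|\leq\eps$.

\begin{definition}[The smeared field]\label{def.smear}
Let $U$ have law $\mu$. Given $U$, let the variables $\eta_e$, indexed by positively oriented edges, be independent with densities
\[
\rho_e(t|U):=\rho(t)\exp\bigl(tJ_e(U)-\Lambda(J_e(U))\bigr).
\]
Write $\mathbb P$ and $\E$ for the joint law and its expectation. Set $W:=e^{i\eta}U$, and let $\cW$ be the $\sigma$-algebra generated by the holonomies $W_p$. For a finitely supported one form $a$, let
\[
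\Psi(a):=\sum_ea_e\psi_e,\qquad
\psi_e:=-\frac{\rho_e'(\eta_e|U)}{\rho_e(\eta_e|U)}=\frac{3N}4\tan\frac{N\eta_e}8-J_e(U).
\]
\end{definition}

The densities $\rho_e(\cdot|U)$ are $C^1$ and compactly supported. Given $U$, the $\psi_e$ are independent and
\begin{equation}\label{e.psi}
\E[\psi_e|U]=0,\qquad\E[\psi_e^4|U]\leq C_*.
\end{equation}

\begin{notation}
Let $\|\nabla a\|^2:=\sum_e\sum_{j=1}^d(a_{e+e_j}-a_e)^2$. The components of a two form are written $\Omega_\alpha(x)$, where $x$ is the base point (smallest vertex) of the plaquette and $\alpha$ is its pair of directions. A random two form is \textbf{stationary} if $\Omega_\alpha(x)=\tau_x\Omega_\alpha(0)\in L^2(\mathbb P)$. Its covariance is the matrix
\[
\cC_\Omega(x):=\bigl[\Cov(\Omega_\alpha(0),\Omega_{\alpha'}(x))\bigr]_{\alpha,\alpha'}.
\]
It is \textbf{quasi-local} if, for every $r\geq1$, each $\Omega_\alpha(0)$ is within $Ce^{-cr}$ in $L^2$ of a bounded gauge invariant function of the variables on edges within distance $r$ of the origin. Gauge transformations act trivially on $\eta$.
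\end{notation}

\subsection{Statement of the theorems}

\begin{theorem}[Massless phase]\label{thm.main}
For each $d\geq4$ there is $M=M(d)$ such that, under Assumption \ref{ass}, every periodic state has the following properties.
\begin{enumerate}
\item There is no mass gap. That is, the spectrum of $T$ meets $(1-s,1)$ for every $s>0$.
\item There is a closed, stationary, quasi-local two form $\Phi$, whose components are observables of $U$ alone, such that
\begin{equation}\label{e.slow}
\sum_{|x|\leq R}(1+|x|)\,|\cC_\Phi(x)|\geq c_*R\quad\text{for all large }R,
\end{equation}
with $c_*>0$. In particular $\cC_\Phi$ is not absolutely summable and
\[
\limsup_{|x|\to\infty}|x|^d|\cC_\Phi(x)|>0.
\]
\end{enumerate}
\end{theorem}

The exponent $d$ is that of the field strength in free Maxwell theory.

\begin{corollary}[Wilson's action]\label{cor.wilson}
Let $N>M^2$, and realize $SU(N)$ as a matrix group through the direct sum $\pi$ of its fundamental and adjoint representations. If $M\leq\beta\leq N/M$, then no periodic state for Wilson's action $\beta\sum_p\Re\Tr\pi(U_p)$ has a mass gap.
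\end{corollary}

\begin{proof}
Since $\Tr\pi(g)=N\tr g+N^2|\tr g|^2-1$, this is case (I) with $\beta_F=\beta N$ and $\beta_A=\beta N^2$.
\end{proof}

This model has a gap at small $\beta$ by \cite{OS}, so it undergoes a phase transition.

\begin{corollary}[Confinement without a mass gap]\label{cor.area}
In case (II), every periodic state is massless, and yet the holonomy around each rectangular loop $\ell$ satisfies
\begin{equation}\label{e.area}
|\E[\tr U_\ell]|\leq\exp\left(-\frac{\operatorname{area}(\ell)}{2(d-1)}\right).
\end{equation}
\end{corollary}

The estimate (\ref{e.area}) is of a standard kind and is proved in Appendix \ref{sec.B}. The main theorem rests on the next three results. In each of them Assumption \ref{ass} is in force and $\mu$ is a periodic state.

\begin{theorem}[Integration by parts]\label{thm.ibp}
If $M$ is large enough, then for all $f\in L^2(\cW)$ and all finitely supported one forms $a$,
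\begin{equation}\label{e.ibp}
|\E[f\,\Psi(a)]|\leq C_*\|\nabla a\|\,\|f\|_{L^2}.
\end{equation}
\end{theorem}

With $\|a\|$ in place of $\|\nabla a\|$ this would be immediate from (\ref{e.psi}). The content of the theorem is the gain of one derivative.

\begin{theorem}[Rough plaquettes are rare]\label{thm.rough}
Call $p$ \textbf{rough} if $\delta(U_p)>1/50$. Given $q>0$, if $M\geq M(d,q)$ then every finite set $\Gamma$ of plaquettes satisfies
\[
\mu(\text{all }p\in\Gamma\text{ are rough})\leq q^{|\Gamma|}.
\]
\end{theorem}

\begin{theorem}[Closed flux]\label{thm.flux}
If $M$ is large enough, there is a $\cW$-measurable, closed, stationary, quasi-local two form $F$ such that for all finitely supported $a$,
\begin{equation}\label{e.response}
\E[\langle F,\dd a\rangle\,\Psi(a)]\geq\tfrac12\|\dd a\|^2.
\end{equation}
\end{theorem}

\subsection{Proof of Theorem \ref{thm.main}}\label{sec.2.3}

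Fix a smooth compactly supported one form $A=\sum_jA_jdx_j$ on $\R^d$ which is not closed. For $R\geq1$, let $a_R$ take the value $RA_j(x/R)$ on the edge $(x,x+e_j)$, and let $h_R:=\dd a_R$. For large $R$,
\begin{equation}\label{e.test}
\|\nabla a_R\|^2\leq CR^d,\qquad\|h_R\|^2\geq cR^d.
\end{equation}
By Lemma \ref{lem.closed}, every closed stationary two form $\Omega$ satisfies
\begin{equation}\label{e.closed}
\Var\langle\Omega,h_R\rangle\leq CR^{d-1}\sum_{|x|\leq CR}(1+|x|)\,|\cC_\Omega(x)|.
\end{equation}
The right side is $o(R^d)$ if $\cC_\Omega$ is absolutely summable.

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $\Phi:=\E[F|U]$ and $Y:=F-\Phi$. Both are closed and stationary. Both are quasi-local, because $\rho_e(\cdot|U)$ depends locally and gauge invariantly on $U$. The local approximations to $Y$ may be taken to have conditional mean zero given $U$, and distant ones are conditionally independent. So $\cC_Y$ decays exponentially, and (\ref{e.closed}) gives
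\begin{equation}\label{e.Y}
\E\langle Y,h_R\rangle^2=o(R^d).
\end{equation}

To allow for several vacua, let $\Pi_j$ be the orthogonal projection of $L^2(\mathbb P)$ onto the $\tau_{e_j}$-invariant functions. It is the strong limit of the averages $n^{-1}\sum_{l<n}\tau_{le_j}$. The operator $Q:=\prod_j(1-\Pi_j)$ is an orthogonal projection which commutes with translations and annihilates constants. It preserves both $\cW$-measurability and $U$-measurability.

Since $Y$ is centered and $\cC_Y$ decays, $\Pi_jY=0$. Hence $QF=Q\Phi+Y$. The difference $F-QF=\Phi-Q\Phi$ is a function of $U$, so it is orthogonal to $\Psi(a)$ by (\ref{e.psi}). Theorems \ref{thm.flux} and \ref{thm.ibp} now give
\[
\tfrac12\|h_R\|^2\leq\E[\langle QF,h_R\rangle\Psi(a_R)]\leq C_*\|\nabla a_R\|\,\|\langle QF,h_R\rangle\|_{L^2}.
\]
Together with (\ref{e.test}) and (\ref{e.Y}), this shows that for large $R$
\begin{equation}\label{e.lower}
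\Var\langle\Phi,h_R\rangle\geq\Var\langle Q\Phi,h_R\rangle\geq c_*R^d.
\end{equation}
Comparing with (\ref{e.closed}) proves (\ref{e.slow}). The left side of (\ref{e.slow}) would be $o(R)$ if $\cC_\Phi$ were absolutely summable or $o(|x|^{-d})$. This proves item (2).

Suppose now that there is a mass gap $m$. By lattice symmetry it holds in every coordinate direction. Let $f,f'\in L^2(\mu)$ be observables of the slab $\{|x_1|\leq r\}$, and let $x=(n,x')$ with $n\geq2r$. Then
\[
\E[f\,\tau_xf']=\bigl(\theta\tau_{-re_1}f,\;T^{n-2r}\tau_{(r,x')}f'\bigr).
\]
Taking Ces\`aro limits in $n$, we see that $\E[\Pi_1f\cdot\tau_xf']$ is the same expression with $T^{n-2r}$ replaced by the projection onto $\ker(1-T)$. The norm defined by $(\cdot,\cdot)$ is at most the $L^2$ norm, so
\[
|\E[(1-\Pi_1)f\cdot\tau_xf']|\leq e^{-m(n-2r)}\|f\|_{L^2}\|f'\|_{L^2}.
\]
The function $\prod_{j\neq1}(1-\Pi_j)f$ is an observable of the same slab with no larger norm. Therefore the same bound holds for $|\E[Qf\cdot\tau_xf']|$.

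Given any large $x$, use this bound in the direction of its largest coordinate, with $r=\lfloor|x|/4\rfloor$ and with $f,f'$ the local approximations to two components of $\Phi(0)$. We find $|\cC_{Q\Phi}(x)|\leq C_*e^{-c_*|x|}$. But $Q\Phi$ is closed and stationary, so (\ref{e.closed}) contradicts (\ref{e.lower}). This proves item (1).
\end{proof}

\section{Heuristic arguments}\label{sec.3}

Nothing in this section is used in the proofs.

Suppose first that the gauge group were $U(N)$. Then $U\to e^{ia}U$ would preserve Haar measure, and integration by parts would give
\[
\E[\partial_af]=-\E[f\,\langle J,a\rangle],\qquad
\E\langle J,a\rangle^2=-\sum_p\E[\ddot S(U_p)](\dd a)_p^2\leq4b\|\dd a\|^2.
\]
For $U(1)$ these are the Schwinger--Dyson identities used by Gross \cite{Gross} and Driver \cite{Driver87}. Suppose also that every $U_p$ were close to $1$. Then $F_p=\Im\tr\log U_p$ would be closed, with $\partial_aF=\dd a$. Taking $f=\langle F,\dd a\rangle$ gives $\Var\langle F,\dd a\rangle\geq\|\dd a\|^2/4b$. So the spectral density of $F$ is bounded below on exact forms and vanishes on co-exact forms. It cannot be continuous at zero momentum. This is the familiar signature of a photon, as in \cite{FS}.

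Neither supposition is true. In $SU(N)$ only shifts with values in $(2\pi/N)\Z$ are allowed. Equivalently, we have a $U(N)$ theory with a Higgs field in the determinant representation, and this field could make the photon massive. We smear over a few multiples of $2\pi/N$ to make the shifts continuous, and must then show that the Higgs field is disordered. The smearing changes the action by $O(b/N)$ per plaquette at first order and $O(b/N^2)$ at second order. The factor $e^{tJ_e}$ in Definition \ref{def.smear}, which resembles the drift of a Langevin step, cancels the first order term. Given the smeared field, what remains is a spin system at inverse temperature $O(b/N^2)$.

The second supposition fails on a sparse set, where $\dd F$ is the current of magnetic monopoles. For $d\geq4$ the current in each finite cluster bounds a nearby Dirac surface. Subtracting these surfaces restores $\dd F=0$ and changes the response to $a$ only slightly. For $d=3$ a cluster can carry a net charge and this step breaks down.

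\section{Rigorous integration by parts}\label{sec.4}

We use Definition \ref{def.smear} on the torus, with $\mu_L$ in place of $\mu$. Let $\chi_x\in\R/2\pi\Z$ be uniform variables at the sites, independent of each other and of $(U,\eta)$, and put
\[
\hat W:=e^{i(\eta+\dd\chi)}U.
\]
Then $\hat W_p=W_p=e^{i(\dd\eta)_p}U_p$. All estimates in this section are uniform in $L$.

We need the following case of the covariance estimate in Dobrushin's uniqueness regime; see \cite{Follmer} or \cite[Section 8.2]{Georgii}. It applies because the interdependence matrix has bounded range and entries $O(v_0)$.

\begin{lemma}\label{lem.dob}
There is $v_0=v_0(d)>0$ with the following property. Start with a product probability measure for spins $\omega_x$ on the torus, with values in a standard Borel space. Tilt it by $\exp\sum_xv_x$, where $v_x$ depends on the spins within distance $2$ of $x$ and $|v_x|\leq v_0$. If $f$ and $f'$ depend on the spins within distance $2$ of $x$ and $y$ respectively, then under the tilted measure
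\[
|\Cov(f,f')|\leq Ce^{-2|x-y|}\|f\|_\infty\|f'\|_\infty.
\]
\end{lemma}

\subsection{Conditioning on the smeared field}

\begin{proposition}\label{pro.cond}
If $M$ is large and the base points of $e$ and $e'$ are at distance $r$, then
\[
\E\,|\Cov(\psi_e,\psi_{e'}\,|\,\hat W)|\leq C_*e^{-r/2}.
\]
\end{proposition}

\begin{proof}
The map $(g,t)\mapsto e^{it}g$ is a covering homomorphism $K\times\R\to U(N)$ with fundamental domain $K\times[0,2\pi/N)$. Hence for Borel $u\geq0$,
\[
\int_K\int_\R u(g,t)\,dt\,dg=\frac{2\pi}N\int_{U(N)}\sum_{t:\,e^{-it}w\in K}u(e^{-it}w,t)\,dw.
\]
Let $I_e:=\{t\in\R:e^{-i(t+(\dd\chi)_e)}\hat W_e\in K\}$, which is a coset of $(2\pi/N)\Z$. By the last formula, the conditional law of $(\chi,\eta)$ given $\hat W$ is proportional to
\begin{equation}\label{e.post}
\exp\Bigl(H(U)+\langle J(U),\eta\rangle-\sum_e\Lambda(J_e(U))\Bigr)\cdot
\prod_xd\chi_x\prod_e\Bigl(\frac{2\pi}N\sum_{t\in I_e}\rho(t)\,\delta_t(d\eta_e)\Bigr),
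\end{equation}
where $U=e^{-i(\eta+\dd\chi)}\hat W$ and $\delta_t$ is the point mass at $t$.

Each factor in the last product is a probability measure, whatever the value of $\chi$. Indeed, $\cos^6s$ contains only the frequencies $0,\pm2,\pm4,\pm6$, so $\sum_{l=0}^3\cos^6(s+l\pi/4)$ is constant. Thus the sum of $\rho$ over a coset does not depend on the coset, and integration shows that it equals $N/2\pi$.

We may therefore realize the product in (\ref{e.post}) with independent spins. Take independent uniform variables $u_e\in[0,1]$, and let $\eta_e$ be the $u_e$-quantile of its factor. Let $\omega_x$ consist of $\chi_x$ and the $u_e$ for the edges based at $x$. For fixed $\hat W$, each $\eta_e$ is a function of the spins at the ends of $e$.

By (\ref{e.J}), the exponent in (\ref{e.post}) equals $\sum_pv_p+\sum_ev_e$ up to a function of $\hat W$, where
\[
v_p:=S(U_p)+(\dd\eta)_p\dot S(U_p)-S(\hat W_p),\qquad
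v_e:=\Lambda(J_e(\hat W))-\Lambda(J_e(U)).
\]
Since $|\dd\eta|\leq4\eps$, Taylor's theorem and (\ref{e.derivs}) give
\[
|v_p|\leq32\,b\eps^2,\qquad|v_e|\leq32(d-1)\,b\eps^2.
\]
By (\ref{e.b}) both are at most $C/M$. For fixed $\hat W$, each of $v_p$, $v_e$ and $\psi_e$ depends only on spins within distance $2$ of the base point. So for large $M$, Lemma \ref{lem.dob} applies to the conditional law, uniformly in $\hat W$.

Finally, truncate $\psi_e$ and $\psi_{e'}$ at height $\lambda$. By (\ref{e.psi}) this changes them by at most $C_*/\lambda$ in $L^2$. Hence
\[
\E\,|\Cov(\psi_e,\psi_{e'}|\hat W)|\leq C\lambda^2e^{-2r}+C_*/\lambda,
\]
and we take $\lambda=e^{r/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.ibp}}

\begin{proof}
Let $\hat\psi_e:=\E[\psi_e|\hat W]$ and $\cI_L(e,e'):=\E[\hat\psi_e\hat\psi_{e'}]$. This is the Fisher information of $\hat W$ for scalar shifts. It is a translation invariant, non-negative definite kernel. For $e\neq e'$ we have $\E[\psi_e\psi_{e'}]=0$, and so $\cI_L(e,e')=-\E\Cov(\psi_e,\psi_{e'}|\hat W)$. By Proposition \ref{pro.cond} and (\ref{e.psi}), $\cI_L$ is bounded and decays exponentially, uniformly in $L$.

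If $f$ is smooth, integration by parts in $\eta$ with $U$ and $\chi$ fixed gives
\[
\E[f(\hat W)\Psi(a)]=\frac d{ds}\Big|_0\E[f(e^{isa}\hat W)].
\]
When $a=\dd\lambda$ for a zero form $\lambda$, the right side vanishes, because $\chi+s\lambda$ has the same law as $\chi$. Thus $\langle\hat\psi,\dd\lambda\rangle=0$, and
\begin{equation}\label{e.ward}
\sum_{e'}\cI_L(e,e')(\dd\lambda)_{e'}=0.
\end{equation}

Pass to a subsequence of the sequence defining $\mu$ along which $\cI_L$ converges pointwise to a kernel $\cI$ on $\Z^d$. This kernel is translation invariant, non-negative definite and exponentially decaying. It satisfies (\ref{e.ward}) for finitely supported $\lambda$. Take $\lambda(x)=x_j\varphi(x/R)$, where $\varphi\in C_c^\infty(\R^d)$ equals $1$ near $0$, and let $R\to\infty$. By dominated convergence, the sum of $\cI(e,e')$ over all $e'$ in direction $j$ is zero.

The Fourier transform $\hat\cI(\xi)$ is therefore a smooth, non-negative definite $d\times d$ matrix function with $\hat\cI(0)=0$. Its trace has a minimum at $0$, so $|\hat\cI(\xi)|\leq C_*|\xi|^2$ on $[-\pi,\pi]^d$. By Plancherel's theorem,
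\begin{equation}\label{e.fisher}
\langle a,\cI a\rangle\leq C_*\|\nabla a\|^2.
\end{equation}

Now let $f$ be a continuous function of finitely many $W_p$. On the torus it is a function of $\hat W$, so
\[
|\E[f\Psi(a)]|^2=|\E[f\langle\hat\psi,a\rangle]|^2\leq\E[f^2]\,\langle a,\cI_La\rangle.
\]
Both $\E[f\Psi(a)|U]$ and $\E[f^2|U]$ are continuous local functions of $U$ which do not depend on $L$ once $L$ is large. Letting $L\to\infty$ and using (\ref{e.fisher}) proves (\ref{e.ibp}) for such $f$. These functions are dense in $L^2(\cW)$.
\end{proof}

\section{Rough plaquettes}\label{sec.5}

A single outlying eigenvalue costs action of order $\beta_A/N$. In the 't~Hooft regime this is much smaller than the free energy per site, so crude bounds on partition functions cannot detect it. We use instead a form of Gaussian domination \cite{FSS}. For point masses at central elements, the inequality below is the well-known bound on twisted partition functions; compare \cite{TY}.

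\begin{proposition}\label{pro.kick}
Let $\nu$ be a probability measure on $U(N)$ which is invariant under conjugation and inversion, and let
\[
f_\nu(g):=\int e^{S(gk)-S(g)}\,d\nu(k).
\]
If all plaquettes of a set $\Gamma$ contain a common coordinate direction, then
\[
\int\prod_{p\in\Gamma}f_\nu(U_p)\,d\mu_L\leq1.
\]
\end{proposition}

\begin{proof}
Expanding the exponential shows that on $U(N)$ the function $e^S$ is an absolutely convergent sum of irreducible characters with non-negative coefficients. Convolution with $\nu$ multiplies each of these characters by a number in $[-1,1]$. Restricting to $K$ and collecting terms, we get
\[
e^S=\sum_\pi c_\pi\Tr\pi,\qquad e^Sf_\nu=\sum_\pi m_\pi c_\pi\Tr\pi,\qquad c_\pi\geq0,\quad|m_\pi|\leq1,
\]
where $\pi$ runs over the irreducible representations of $K$.

Call the common direction time, and let $E_0$ be the set of edges in a time slice. We use the following operators on $L^2(K^{E_0})$. Let $\mathsf A$ be convolution by $e^S$ in every variable, which is non-negative and of trace class. Let $\mathsf P$ be the average over gauge transformations, and $\mathsf V>0$ multiplication by the weight of the plaquettes in the slice. Let $\mathsf M_t$ be the contraction which applies the multiplier $(m_\pi)$ in each variable $e$ such that the plaquette $e\times[t,t+1]$ belongs to $\Gamma$. The operators $\mathsf A$, $\mathsf P$ and $\mathsf M_t$ commute.

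Integration over the edges joining two consecutive slices produces $\mathsf P$. With $\mathsf B:=(\mathsf{AP})^{1/2}\mathsf V(\mathsf{AP})^{1/2}\geq0$, it follows that
\[
Z_L\int\prod_{p\in\Gamma}f_\nu(U_p)\,d\mu_L=\Tr\prod_{t=1}^L(\mathsf V\mathsf A\mathsf M_t\mathsf P)=\Tr\prod_{t=1}^L(\mathsf B\mathsf M_t).
\]
By H\"older's inequality for Schatten norms, this is at most $\Tr\mathsf B^L=Z_L$.
\end{proof}

\begin{lemma}\label{lem.gain}
There is a measure $\nu$ as in Proposition \ref{pro.kick} such that $f_\nu(g)\geq\lambda(M)$ whenever $\delta(g)\geq\delta_0:=1/50$. Here $\lambda(M)$ depends only on $M$ and tends to infinity with $M$.
\end{lemma}

\begin{proof}
Let $\nu=\frac13(\nu_1+\nu_2+\nu_3)$. Here $\nu_1$ is Haar measure on $U(N)$, $\nu_2$ is uniform on the scalar unitaries, and $\nu_3$ is the law of $1+(e^{is}-1)vv^*$ for an independent uniform angle $s$ and uniform unit vector $v\in\mathbb C^N$.

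For $r\leq1$, an $r$-separated subset of the unit sphere of an $n$-dimensional real normed space has at most $(3/r)^n$ points. By invariance, a ball of radius $r$ therefore has measure at least $(r/3)^{2N^2}$ in $U(N)$, and at least $(r/3)^{2N}$ in the unit sphere of $\mathbb C^N$. Write $\tr g=|\tr g|e^{i\phi}$. We use (\ref{e.b}) throughout.

\emph{Case 1: $|\tr g|\leq1/2$.} If $|gk-1|\leq1/4$, then $|\tr gk|\geq3/4$ and $S(gk)-S(g)\geq\beta_A/4-2b$. Hence
\[
f_{\nu_1}(g)\geq12^{-2N^2}\exp\bigl(N^2(M/4-4/M)\bigr).
\]

\emph{Case 2: $|\tr g|>1/2$ and $\delta(e^{i\phi})\geq\delta_0/2$.} Let $n=1$ in case (I) and $n=2$ in case (II). In both cases $1-\cos n\phi\geq\delta_0^2/8$. If $k=e^{i(s-\phi)}$ with $|s|\leq\delta_0/8$, then $\cos ns-\cos n\phi\geq\delta_0^2/16$. In case (II) the term with $\beta_F$ changes by less than $2$. Hence
\[
f_{\nu_2}(g)\geq\frac{\delta_0}{8\pi}\exp\bigl(M\delta_0^2/64-2\bigr).
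\]

\emph{Case 3: $|\tr g|>1/2$ and $\delta(e^{i\phi})<\delta_0/2$.} Now $|g-e^{i\phi}|\geq\delta_0/2$. So $g$ has a unit eigenvector $u$ with eigenvalue $e^{i\sigma}$ such that $1-\cos(\sigma-\phi)\geq\delta_0^2/8$. Let $r=\delta_0^2/80$, and let $k=1+(e^{is}-1)vv^*$ with $|v-u|\leq r$ and $|s-(\phi-\sigma)|\leq r$. Then
\[
N(\tr gk-\tr g)=(e^{is}-1)\,v^*gv
\]
is within $5r$ of $e^{i\phi}-e^{i\sigma}$. Multiplying by $e^{-i\phi}$ and taking real parts gives $|\tr gk|\geq|\tr g|+\delta_0^2/(16N)$. Therefore $|\tr gk|^2\geq|\tr g|^2+\delta_0^2/(16N)$. The other terms of $S$ change by at most $4b/N$. Hence
\[
f_{\nu_3}(g)\geq\frac r\pi\Bigl(\frac r3\Bigr)^{2N}\exp\bigl(N(M\delta_0^2/16-8/M)\bigr).
\]

Each of the three lower bounds tends to infinity with $M$, uniformly in $N\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rough}]
Some direction is contained in at least $2|\Gamma|/d$ plaquettes of $\Gamma$. Apply Proposition \ref{pro.kick} to these plaquettes. When $\lambda(M)\geq1$, Lemma \ref{lem.gain} and Markov's inequality bound the $\mu_L$-probability in question by $\lambda(M)^{-2|\Gamma|/d}$. The event is open, so the bound passes to $\mu$.
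\end{proof}

\section{The closed flux}\label{sec.6}

Two plaquettes are \textbf{adjacent} if their base points are at distance at most $1$. Thus any two plaquettes of a $4$-cell are adjacent. Connected components will be called clusters. For a finite connected set $\gamma$ of plaquettes, let $B(\gamma)$ be the set of plaquettes based within distance $1$ of the smallest box containing the base points of $\gamma$. Then $|B(\gamma)|\leq C|\gamma|^d$. The usual count of connected sets gives
\begin{equation}\label{e.count}
\#\{\gamma\text{ connected}:|\gamma|=n,\ p\in B(\gamma)\}\leq C_1^n,\qquad C_1=C_1(d).
\end{equation}

We take $q=q(d)$ small, and then $M$ so large that Theorem \ref{thm.rough} holds and $4\eps\leq1/100$. By (\ref{e.count}), almost surely every cluster $\Gamma$ of rough plaquettes is finite, and each $p$ lies in only finitely many of the sets $B(\Gamma)$.

\subsection{Removing the monopoles}

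Let $t_0:=1/25$ and $t\in[t_0,2t_0]$. For a $U(N)$-valued field $W$, call $p$ \textbf{$t$-good} if $\delta(W_p)\leq t$ and \textbf{$t$-bad} otherwise. Define a two form by
\[
G^t_p(W):=\begin{cases}\Im\tr\log(z_p^{-1}W_p)&\text{if $p$ is $t$-good},\\0&\text{if $p$ is $t$-bad},\end{cases}
\]
where $z_p\in Z_0$ is nearest to $W_p$ and $\log$ is the principal branch. Note that $|G^t_p|\leq1$. The form $\dd G^t$ is a version of the monopole current of DeGrand and Toussaint \cite{DT}. The next lemma is an instance of the principle that fields with small plaquettes have a well-defined topology \cite{Luscher}.

\begin{lemma}\label{lem.cube}
$\dd G^t$ vanishes on every cube whose six faces are $t$-good.
\end{lemma}

\begin{proof}
By the lattice Bianchi identity, suitable conjugates of the six outward oriented face holonomies, taken in a suitable order, have product $1$. Write them as $z_je^{X_j}$ with $z_j\in Z_0$ and $X_j$ the principal logarithm. The path $k(s):=e^{sX_1}\cdots e^{sX_6}$ satisfies $|k(s)-1|\leq12t_0<1$ for $0\leq s\leq1$. Since $k(1)\in Z_0$, we must have $k(1)=1$. The continuous functions $\Tr\log k(s)$ and $s\sum_j\Tr X_j$ are both logarithms of $\det k(s)$, and they agree at $s=0$. So they agree at $s=1$, and $\sum_j\Tr X_j=0$.
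\end{proof}

We now consider fields $W=e^{i\eta}U$ with $|\dd\eta|\leq1/50$. This includes the field of Definition \ref{def.smear} and its small perturbations. For such $W$ every $t$-bad plaquette is rough, so every $t$-bad cluster $\gamma$ lies in a rough cluster.

Let $j_\gamma$ be the restriction of $\dd G^t$ to the cubes having a face in $\gamma$. By Lemma \ref{lem.cube}, $\dd G^t=\sum_\gamma j_\gamma$. Each $j_\gamma$ is closed, because the bad plaquettes of any $4$-cell lie in a single cluster. Lemma \ref{lem.fill} gives a two form $\mathsf D_\gamma j_\gamma$, supported in $B(\gamma)$, whose coboundary is $j_\gamma$. This is where $d\geq4$ is needed.

\begin{definition}
Let
\[
F^t(W):=G^t(W)-\sum_\gamma\mathsf D_\gamma j_\gamma,\qquad F(W):=\frac1{t_0}\int_{t_0}^{2t_0}F^t(W)\,dt.
\]
\end{definition}

The sum is locally finite, and $F$ is closed, translation covariant and $\cW$-measurable. Averaging over $t$ smooths the jumps which occur when a plaquette turns bad. Grouping the terms by rough clusters $\Gamma$, we have
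\begin{equation}\label{e.P}
F^t=G^t-\sum_\Gamma P^{t,\Gamma},\qquad P^{t,\Gamma}:=\sum_{\gamma\subset\Gamma}\mathsf D_\gamma j_\gamma,\qquad|P^{t,\Gamma}|\leq C|\Gamma|\,1_{B(\Gamma)}.
\end{equation}
Given $\Gamma$, the form $P^{t,\Gamma}$ depends only on the conjugacy classes of the $W_p$ with $p\in B(\Gamma)$.

\begin{lemma}\label{lem.shift}
Let $|\dd\eta|\leq1/100$, let $a$ be finitely supported, and put $h=\dd a$ and $X(\eta):=\langle F(e^{i\eta}U),h\rangle$. If $|s|\,\|h\|_\infty\leq1/100$, then
\[
\bigl|X(\eta+sa)-X(\eta)-s\|h\|^2\bigr|\leq|s|\,\mathcal E(U),\qquad
\mathcal E(U):=C\sum_\Gamma|\Gamma|^{d+1}\sum_{p\in B(\Gamma)}h_p^2.
\]
\end{lemma}

\begin{proof}
Let $\Delta$ denote the change in a quantity when $\eta$ is replaced by $\eta+sa$. If $p$ is $t$-good for both fields, then $\Delta G^t_p=sh_p$. This holds in particular when $p$ is not rough. Hence
\[
\Delta F^t-sh=\sum_\Gamma E^{t,\Gamma},\qquad E^{t,\Gamma}:=1_\Gamma(\Delta G^t-sh)-\Delta P^{t,\Gamma}.
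\]
By (\ref{e.P}), $E^{t,\Gamma}$ is supported in $B(\Gamma)$ and bounded by $C|\Gamma|$.

Fix $\Gamma$ and let $\sigma:=|s|\sum_{p\in\Gamma}|h_p|$. We have $|\Delta\delta(W_p)|\leq|sh_p|$. So outside a set of $t$ of measure at most $\sigma$, no plaquette of $\Gamma$ changes status. For these $t$ the bad clusters $\gamma\subset\Gamma$ are the same for both fields. On the faces of a cube with a face in $\gamma$ we then have $\Delta G^t=sh-sh1_\gamma$. Since $\dd h=0$, this gives $\Delta j_\gamma=-s\,\dd(h1_\gamma)$. By the linearity of $\mathsf D_\gamma$ and the bound in Lemma \ref{lem.fill}, $|E^{t,\Gamma}|\leq C\sigma$ for these $t$.

The average of $|E^{t,\Gamma}|$ over $t$ is therefore at most $C|\Gamma|\sigma1_{B(\Gamma)}$. Pairing with $|h|$ and summing over $\Gamma$ gives the bound
\[
C|s|\sum_\Gamma|\Gamma|\Bigl(\sum_{p\in B(\Gamma)}|h_p|\Bigr)^2.
\]
Now use the Cauchy--Schwarz inequality and $|B(\Gamma)|\leq C|\Gamma|^d$.
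\end{proof}

\subsection{Proof of Theorem \ref{thm.flux}}

\begin{proof}
Drop from (\ref{e.P}) all clusters with $|\Gamma|>r$, and average over $t$. The value at $p$ of the result is a bounded gauge invariant function of the variables within distance $Cr$ of $p$. By (\ref{e.count}), Theorem \ref{thm.rough} and Minkowski's inequality, its $L^2$ distance from $F_p$ is at most
\[
C\sum_{n>r}n\,C_1^nq^{n/2}\leq Ce^{-r}
\]
when $q$ is small. So $F$ is stationary and quasi-local.

To prove (\ref{e.response}), condition on $U$ and on the $\eta_e$ outside the support of $a$. The finitely many remaining variables have a $C^1$ compactly supported density $\varrho$. By (\ref{e.P}), $X$ is a bounded Borel function of them near the support of $\varrho$. Therefore, as $s\to0$,
\[
\int\frac{X(\eta+sa)-X(\eta)}s\,\varrho(\eta)\,d\eta=\int X(\eta)\frac{\varrho(\eta-sa)-\varrho(\eta)}s\,d\eta\longrightarrow\int X\,\Psi(a)\,\varrho\,d\eta.
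\]
By Lemma \ref{lem.shift}, the limit is at least $\|h\|^2-\mathcal E(U)$. Taking expectations and using (\ref{e.count}) again,
\[
\E[X\Psi(a)]\geq\|h\|^2\Bigl(1-C\sum_{n\geq1}n^{d+1}(C_1q)^n\Bigr)\geq\tfrac12\|h\|^2,
\]
provided $q=q(d)$ is small enough.
\end{proof}

\appendix

\section{Closed forms on the lattice}\label{sec.A}

The first lemma is the usual lattice Poincar\'e lemma; compare \cite{FS}.

\begin{lemma}\label{lem.fill}
Let $d\geq4$ and let $\gamma$ be a finite connected set of plaquettes. There is a linear map $\mathsf D_\gamma$, from closed three forms supported on cubes with a face in $\gamma$ to two forms supported in $B(\gamma)$, such that
\[
\dd\,\mathsf D_\gamma j=j,\qquad\|\mathsf D_\gamma j\|_\infty\leq d\,\|j\|_1.
\]
The family $(\mathsf D_\gamma)$ is translation covariant.
\end{lemma}

\begin{proof}
On the dual lattice, $j$ is a cycle of dimension $d-3\geq1$. It lies in the box obtained by enlarging the bounding box of the base points of $\gamma$ by $1/2$. Collapse this box to its smallest corner, one coordinate at a time. Let $\mathsf D_\gamma$ send a cell to the sum of the oriented prisms which it sweeps out. There are at most $d$ of them, and each has coefficients in $\{0,\pm1\}$. This is a chain homotopy between the identity and the collapse, and the collapse annihilates chains of positive dimension. So the boundary of $\mathsf D_\gamma j$ is $j$. Returning to the original lattice gives the lemma.
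\end{proof}

\begin{lemma}\label{lem.closed}
Let $h_R$ be as in Section \ref{sec.2.3}. Every closed stationary two form $\Omega$ satisfies (\ref{e.closed}).
\end{lemma}

\begin{proof}
Write $\cC=\cC_\Omega$ and $\Sigma_R:=R^{-1}\sum_{|x|\leq CR}(1+|x|)|\cC(x)|$. Fix $\varphi\in C_c^\infty(\R^d)$ with $\varphi(0)=1$.

For fixed $\alpha$, the two form $\omega_{\alpha'}(x):=\cC_{\alpha\alpha'}(x)$ is closed. Given $\alpha'=(i,j)$, choose $l\notin\{i,j\}$. In terms of forward differences,
\[
\nabla_l\omega_{ij}+\nabla_i\omega_{jl}+\nabla_j\omega_{li}=0.
\]
Multiply by $x_l\varphi(x/R)$ and sum by parts. The backward difference of this function in direction $l$ is $\varphi(x/R)+O((1+|x|)/R)$. In the other directions it is $O((1+|x|)/R)$. All these terms vanish for $|x|>CR$. Hence
\begin{equation}\label{e.zero}
\Bigl|\sum_x\cC_{\alpha\alpha'}(x)\varphi(x/R)\Bigr|\leq C\Sigma_R.
\end{equation}

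Next,
\[
\Var\langle\Omega,h_R\rangle=\sum_{\alpha,\alpha',x}\cC_{\alpha\alpha'}(x)\,\Theta_{\alpha\alpha'}(x),\qquad
\Theta_{\alpha\alpha'}(x):=\sum_yh_{R,\alpha}(y)\,h_{R,\alpha'}(y+x).
\]
The form $h_R$ is bounded, is supported in $\{|y|\leq CR\}$, and has Lipschitz constant $C/R$. So $|\Theta(0)|\leq CR^d$. Moreover $\Theta(x)-\Theta(0)\varphi(x/R)$ is bounded by $CR^{d-1}|x|$ and vanishes for $|x|>CR$. Together with (\ref{e.zero}), this gives $\Var\langle\Omega,h_R\rangle\leq CR^d\Sigma_R$.
\end{proof}

\section{The area law}\label{sec.B}

We reduce to a $\Z_2$ theory as in Mack and Petkova \cite{MP} and Fr\"ohlich \cite{Frohlich}, and then iterate its loop equation.

\begin{proof}[Proof of Corollary \ref{cor.area}]
Masslessness is part of Theorem \ref{thm.main}. Since $N$ is even, $-1\in K$. Multiplying each $U_e$ by a sign $z_e$ affects only the first term of (\ref{e.action}). Averaging over these signs on the torus gives
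\[
\int\tr U_\ell\,d\mu_L=\int\tr U_\ell\;[z_\ell]_U\,d\mu_L.
\]
Here $z_\ell=\prod_{e\in\ell}z_e$, and $[\,\cdot\,]_U$ is expectation for the weight $\exp\sum_pb_pz_{\partial p}$ with $b_p=\beta_F\Re\tr U_p$.

Let $\ell'$ be any non-empty boundary modulo $2$, and let $e\in\ell'$. Summing over $z_e$ gives
\[
[z_{\ell'}]_U=\Bigl[z_{\ell'}\tanh\Bigl(\sum_{p\ni e}b_pz_{\partial p}\Bigr)\Bigr]_U.
\]
Expand $\tanh$ in its power series. The right side becomes a combination of terms $[z_{\ell'+\partial\Gamma}]_U$ with $|\Gamma|\leq2(d-1)$. The absolute values of the coefficients sum to at most $\tan(2(d-1)\beta_F)\leq\tan\frac14<e^{-1}$.

Let $u(n)$ be the supremum of $|[z_{\ell'}]_U|$ over the boundaries $\ell'$ whose smallest filling modulo $2$ has at least $n$ plaquettes. Then $u\leq1$, and $u(n)\leq e^{-1}u(n-2(d-1))$ for $n\geq1$. So $u(n)\leq e^{-n/(2(d-1))}$. For large $L$, projection onto the plane of $\ell$ shows that every filling of $\ell$ has at least $\operatorname{area}(\ell)$ plaquettes. Letting $L\to\infty$ proves (\ref{e.area}).
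\end{proof}

\end{document}
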